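\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.1in, footskip=1cm]{geometry}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\le{\leqslant} \def\ge{\geqslant}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\card}{card}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\K}{\mathbb K}
\newcommand{\T}{\mathbb T}

\begin{document}
\title[Equidistribution of polynomial sequences]{Equidistribution of polynomial sequences in function fields: a nearly optimal exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11J71, 11L15, 11T55}
\keywords{Equidistribution, Weyl sums, function fields, polynomial method}

\begin{abstract}
Let $\F_q$ have characteristic $p$, and let $f(x)=\sum\alpha_rx^r$ be a polynomial of degree at most $D$ over $\F_q((1/t))$. Champagne, Ge, L\^e, Liu and Wooley showed that $(f(u))_{u\in\F_q[t]}$ is totally equidistributed when some $\alpha_k$ with $p\nmid k$ is irrational and no exponent $p^vk$ with $v\ge1$ occurs in $f$. We prove a quantitative form of this theorem, with minor arc exponent $c_q/(D(\log D)^5)$, in every characteristic. For fixed $q$ this is best possible up to a factor $O((\log D)^5)$, whereas Vinogradov's method leads to exponents of order $D^{-2}$. The accompanying rational approximations have essentially optimal height.
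\end{abstract}

\maketitle

\section{Introduction}
Weyl \cite{Wey1916} proved that a real polynomial with an irrational non-constant coefficient is equidistributed modulo $1$ on the integers. The rate of equidistribution is governed by minor arc estimates for the associated exponential sums. For a sum of length $X$ and large degree $D$, the main conjecture in Vinogradov's mean value theorem \cite{BDG2016, Woo2019} saves a factor of about $X^{1/(D(D-1))}$. Montgomery \cite[Chapter 3]{Mon1994} has conjectured that one can save about $X^{1/D}$. We show in this paper that over $\F_q[t]$, for any fixed $q$, the conjectured exponent can be reached to within a power of $\log D$.\par

Let $\F_q$ be the field of $q$ elements and $p$ its characteristic, and put $\K=\F_q(t)$ and $\K_\infty=\F_q((1/t))$. An element of $\K_\infty\setminus\K$ is called {\it irrational}. For $\alpha=\sum a_it^i\in\K_\infty$, write $\ord\alpha$ for the largest $i$ with $a_i\ne0$, with $\ord0=-\infty$, and put
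\[
\{\alpha\}=\sum_{i<0}a_it^i,\qquad \res\alpha=a_{-1},\qquad e(\alpha)=\exp(2\pi{\rm i}\tr(\res\alpha)/p),
\]
where $\tr:\F_q\to\F_p$ is the trace. Let $\mu$ be the Haar probability measure on $\T=\{\alpha:\ord\alpha<0\}$, and let $\G_N$ be the set of $u\in\F_q[t]$ with $\ord u<N$. The sequence $(f(u))_{u\in\F_q[t]}$ is {\it totally equidistributed in $\T$} if, for all $m,s\in\F_q[t]$ with $m\ne0$ and every ball $\mathcal B\subset\T$, the proportion of $u\in\G_N$ with $\{f(mu+s)\}\in\mathcal B$ tends to $\mu(\mathcal B)$ as $N\to\infty$.\par

Carlitz \cite{Car1952} proved the analogue of Weyl's theorem for degrees below $p$, and observed that it fails in general. Larger degrees were treated by L\^e, Liu and Wooley \cite{LLW2025}. Their conjecture on the subject was settled by Champagne, Ge, L\^e, Liu and Wooley \cite[Theorem 1.3]{CGLLW}: the polynomial
\begin{equation}\label{1.1}
f(x)=\sum_{r\in\mathcal K\cup\{0\}}\alpha_rx^r\in\K_\infty[x]
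\end{equation}
is totally equidistributed whenever $\alpha_k$ is irrational for some $k\in\mathcal K$ satisfying
\begin{equation}\label{1.2}
p\nmid k\quad\text{and}\quad p^vk\notin\mathcal K\quad(v\ge1).
\end{equation}
A different proof of the conjecture, resting on work of Bergelson and Leibman \cite{BL2016}, is due to Ackelsberg \cite{Ack2025}. Ackelsberg and Bergelson \cite[Theorem 3.5]{AB2026} have characterised the totally equidistributed polynomials. These statements are qualitative.\par

To obtain a rate, we measure the irrationality of a coefficient at scale $N$ by
\[
\Theta_{k,N}(\alpha)=\min_{g\in\F_q[t]\setminus\{0\}}\max\bigl(\ord g,\ kN+\ord\{g\alpha\}\bigr).
\]
This quantity tends to infinity with $N$ precisely when $\alpha$ is irrational.

\begin{theorem}\label{theorem1.1}
There is a number $c_q>0$, depending only on $q$, with the following property. Let $D\ge2$ and $\mathcal K\subseteq\{1,\ldots,D\}$, and put
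\begin{equation}\label{1.3}
\sigma=\frac{c_q}{D(\log D)^5}.
\end{equation}
Let $f$ be given by \eqref{1.1}, and suppose that $k\in\mathcal K$ satisfies \eqref{1.2}. Then for all $m,s\in\F_q[t]$ with $m\ne0$, all $N\ge1$ and all balls $\mathcal B\subset\T$, one has
\[
\bigl|q^{-N}\card\{u\in\G_N:\{f(mu+s)\}\in\mathcal B\}-\mu(\mathcal B)\bigr|\ll q^{-\sigma N}+q^{-\Theta_{k,N}(\alpha_k)/(D+2)}.
\]
The implicit constant depends at most on $q$, $D$, $m$ and $s$.
\end{theorem}

This contains \cite[Theorem 1.3]{CGLLW}, and it is uniform in the coefficients other than $\alpha_k$. We deduce it from an estimate for Weyl sums. By \cite[Lemma 3.2]{CGLLW}, every Weyl sum can be rewritten so as to involve only exponents coprime to $p$. We therefore put
\[
\mathcal R=\{r:1\le r\le D,\ p\nmid r\}.
\]

\begin{theorem}\label{theorem1.2}
Let $D\ge2$ and $\varepsilon>0$, and define $\sigma$ by \eqref{1.3}. There is a number $C=C(q,D,\varepsilon)$ with the following property. Suppose that $N\ge1$, that $0\le\eta\le\sigma N$, and that $\alpha_r\in\K_\infty$ $(r\in\mathcal R)$ satisfy
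\begin{equation}\label{1.4}
\biggl|\sum_{u\in\G_N}e\Bigl(\sum_{r\in\mathcal R}\alpha_ru^r\Bigr)\biggr|\ge q^{N-\eta}.
\end{equation}
Then there is a monic $g\in\F_q[t]$ with
\[
\ord g\le(D+\varepsilon)\eta+C\quad\text{and}\quad\ord\{g\alpha_r\}\le-rN+(D+\varepsilon)\eta+C\quad(r\in\mathcal R).
\]
\end{theorem}

The closest earlier estimate is \cite[Theorem 4.3]{CGLLW}, which refines \cite[Proposition 4.2]{LLW2025}. It applies when $\eta\le c'N$, and has $\varepsilon N+C'\eta$ in place of $(D+\varepsilon)\eta+C$, with unspecified constants $c'$ and $C'$ depending on $\mathcal K$ and $q$. It relies on the function field form of Vinogradov's mean value theorem (see \cite{KLZ2014}). For a general polynomial this involves on the order of $D^2$ variables, and so leads to a value of $c'$ of order $D^{-2}$ at best. Sawin \cite{Saw2024} has gone beyond Vinogradov's method by geometric means for the monomial $\alpha x^D$, when $p>D$ and $q$ is large in terms of $D$. Our result concerns the opposite situation, where $q$ is fixed and $D$ is large.\par

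To see how much room remains, suppose that $p\nmid D$, let $\varpi$ be irreducible of degree $\eta\le N/D$, and take $f(x)=x^D/\varpi^D$. The substitution $u\mapsto u+\varpi^{D-1}v$ shows that only multiples of $\varpi$ contribute to the Weyl sum, which therefore equals $q^{N-\eta}$. Meanwhile, one has $\Theta_{D,N}(\varpi^{-D})=D\eta$. Hence the factor $D+\varepsilon$ in Theorem \ref{theorem1.2} cannot be replaced by a number less than $D$. Taking $\eta=\lfloor N/D\rfloor$, we also see that no saving beyond $q^{N/D}$ is possible on the minor arcs $\Theta_{D,N}(\alpha_D)>N-D$. The analogue of Montgomery's conjecture would be Theorem \ref{theorem1.2} with $\sigma=1/D$. We do not prove this: our range for $\eta$ is shorter by a factor $O_q((\log D)^5)$. We make no attempt to optimise $c_q$.\par

The function $u\mapsto\tr\res f(u)$ is a polynomial over $\F_p$ of degree $O_p(\log D)$ in the coordinates of $u$. We difference it only twice. We then bound the resulting sum in terms of the rank of a multiplication operator on a truncated polynomial ring. Unlike the sum itself, this rank is well behaved under extension of scalars, non-linear substitution and degeneration. Dimension arguments of this type go back to Razborov and Smolensky (see \cite{Smo1993}). Our use of them was prompted by work of Chattopadhyay, Hatami, Lee, Lovett, Tal and Viola \cite{CHLLTV}, who showed that they give exponentially small correlation bounds for functions built from many disjoint blocks. Jordan types of such operators, and their tensor products, are also familiar from the work of Han and Monsky \cite{HM1993} on Hilbert--Kunz functions.\par

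We set up the rank bound in \S2. In \S3 we apply it to one particular product of Frobenius twists, and in \S4 we show how to extract this product from any Weyl sum with poorly approximable coefficients. The heights of the approximations are reduced in \S5, completing the proof of Theorem \ref{theorem1.2}. Theorem \ref{theorem1.1} is deduced in \S6.

\section{Preliminaries}
Let $\F$ be an algebraic closure of $\F_p$. A {\it truncated ring} is an algebra
\[
A=\F[x_1,\ldots,x_n]/(x_1^p,\ldots,x_n^p).
\]
Every element $z$ of its maximal ideal $\mathfrak m_A$ satisfies $z^p=0$. The {\it rank} of an element of $A$ is the rank of multiplication by that element, and the {\it defect} of $z\in\mathfrak m_A$ is
\[
\delta(z)=1-\frac{p\rank(z^{p-1})}{\dim A}.
\]
Thus $\delta(z)$ is the proportion of $\dim A$ occupied by Jordan blocks of $z$ of size less than $p$. It is unchanged when further variables are adjoined to $A$.

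\begin{lemma}\label{lemma2.1}
Assign positive weights to $x_1,\ldots,x_n$. Suppose that every monomial of $P\in\F_p[x_1,\ldots,x_n]$ has weight at most $\omega$, where $\omega>0$, and let $z\in A$ be the part of $P$ of weight exactly $\omega$. Then
\[
\biggl|p^{-n}\sum_{\mathbf x\in\F_p^n}\exp(2\pi{\rm i}P(\mathbf x)/p)\biggr|\le\delta(z).
\]
\end{lemma}

\begin{proof}
For $c\in\F_p$, the number $N_c$ of solutions of $P(\mathbf x)=c$ is the rank of multiplication by $1-(P-c)^{p-1}$ on the space of functions $\F_p^n\to\F$. The monomials with all exponents less than $p$ form a basis of this space, and the reduction $x_i^p\mapsto x_i$ strictly lowers weights. Our operator therefore raises weights by at most $(p-1)\omega$, and its component raising weights by exactly $(p-1)\omega$ is multiplication by $-z^{p-1}$ on $A$. If some monomials have independent images under this component, then they have independent images under the full operator, as one sees from the terms of greatest weight in a linear relation. Hence $N_c\ge\rho$, where $\rho=\rank(z^{p-1})$. It follows that
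\[
\biggl|\sum_cN_c\exp(2\pi{\rm i}c/p)\biggr|=\biggl|\sum_c(N_c-\rho)\exp(2\pi{\rm i}c/p)\biggr|\le p^n-p\rho.\qedhere
\]
\end{proof}

From now on we write $\theta=1-(4p)^{-p}$.

\begin{lemma}\label{lemma2.2}
Let $A$ and $A'$ be truncated rings in disjoint sets of variables, and let $z\in\mathfrak m_A$.
\begin{itemize}
\item[(a)] If $z_\lambda$ is a polynomial in $\lambda$ with coefficients in $\mathfrak m_A$, then $\delta(z_\lambda)\le\delta(z_0)$ for all but finitely many $\lambda\in\F$.
\item[(b)] If $y_1,\ldots,y_n\in\mathfrak m_{A'}$, then $\delta(z)\le\delta(z(y_1,\ldots,y_n))$.
\item[(c)] If $z'\in\mathfrak m_{A'}$, then $\delta(z+z')\le\delta(z)\delta(z')$.
\item[(d)] Let $B$ be a multiple of $p-1$. Let $Z_1,\ldots,Z_B$ lie in truncated rings in disjoint variables, each $Z_b$ having rank at least a quarter of the dimension of its ring. If $\xi_1,\ldots,\xi_B$ are new variables, then
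\[
\delta(\xi_1Z_1+\ldots+\xi_BZ_B)\le\theta^{B/(p-1)}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
A minor that is non-zero at $\lambda=0$ has only finitely many zeros, and this gives (a). For $\lambda\ne0$, the substitution $x_i\mapsto\lambda x_i+y_i$ is an automorphism of $A\otimes A'$. Thus $z(\lambda\mathbf x+\mathbf y)$ has defect $\delta(z)$, and (b) follows from (a).\par

Let $J\subseteq A$ be a Jordan block of $z$ of size $p$, generated by $v$. For $v'\in A'$, the component of $(z+z')^{p-1}(v\otimes v')$ along $z^{p-1}v$ is $v'$. Hence all Jordan blocks of $z+z'$ on $J\otimes A'$ have size $p$. The same holds with the two rings interchanged, and (c) follows.\par

By (c), it suffices to prove (d) when $B=p-1$. If $v$ is free of the variables $\xi_b$, then the coefficient of $\xi_1\cdots\xi_{p-1}$ in $(\sum\xi_bZ_b)^{p-1}v$ is $(p-1)!\,Z_1\cdots Z_{p-1}v$. The rank of $(\sum\xi_bZ_b)^{p-1}$ is therefore at least $(4p)^{1-p}$ times the dimension of the whole ring, and this suffices.
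\end{proof}

We also note that linearly independent linear forms $l_1,\ldots,l_j$ in a truncated ring may be taken to be among its variables. Thus the annihilator of $l_1^a$ is $(l_1^{p-a})$ for $0\le a\le p$, and the annihilator of $(l_1\cdots l_j)^{p-1}$ is $(l_1,\ldots,l_j)$. These facts remain true when $\F$ is replaced by $\F(t)$.

\section{Products of Frobenius twists}
Write $A[t]_{<a}$ for the set of polynomials of degree less than $a$ with coefficients in $A$. When $w\in A[t]$, and $r=\sum r_ip^i$ with $0\le r_i<p$, put
\begin{equation}\label{3.1}
w^{[r]}=\prod_iw(t^{p^i})^{r_i}.
\end{equation}
In this section we construct an element of small defect from the coefficients of $w^{[p^j-1]}$. We begin with a single factor. Let $A_n$ be the truncated ring in $w_0,\ldots,w_n$.

\begin{lemma}\label{lemma3.1}
Put $w=w_0+w_1t+\ldots+w_nt^n$. For every integer $a$, the space of $X\in A_n[t]_{<a}$ with $w^{p-1}X=0$ has dimension at most $(|a-n/2|+2\sqrt n)\dim A_n$.
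\end{lemma}

\begin{proof}
For $1\le b\le p$, let $K_n(a,b)$ consist of those $X$ in this space for which $X(0)\in w_0^bA_n$, and put $\iota(a,b)=(p-1)a-b+1$. The extra condition is automatic when $b=1$. It therefore suffices to show that
\begin{equation}\label{3.2}
\dim K_n(a,b)\le p^n\Bigl(\bigl(\iota(a,b)-\tfrac12n(p-1)\bigr)^2+4p^2n\Bigr)^{1/2}.
\end{equation}
We use induction on $n$. One has $\dim K_0(a,b)=\max(\iota(a,b),0)$, so suppose that $n\ge1$. Since $K_n(a,p)=tK_n(a-1,1)$ and $\iota(a,p)=\iota(a-1,1)$, we may also suppose that $b<p$.\par

Write $w=w_0+t\widetilde w$, and identify the truncated ring in $w_1,\ldots,w_n$ with $A_{n-1}$. Expand a non-zero $X\in K_n(a,b)$ as $\sum_{l<p}X_lw_0^l$, with $X_l\in A_{n-1}[t]_{<a}$. Then $X_l(0)=0$ for $l<b$. Since $X$ is a multiple of $w$, it vanishes on substituting $w_0=-t\widetilde w$. If $l$ is the least index with $X_l\ne0$, it follows that
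\begin{equation}\label{3.3}
\widetilde w^{\,l}\bigl(X_l-t\widetilde wX_{l+1}+t^2\widetilde w^2X_{l+2}-\ldots\bigr)=0.
\end{equation}
Multiplication by $\widetilde w^{\,p-1-l}$ shows that $\widetilde w^{\,p-1}X_l=0$. When $l\ge b$, we put $t=0$ in \eqref{3.3}. When $l\le b-2$, both $X_l$ and $X_{l+1}$ are divisible by $t$, and we divide by $t$ before putting $t=0$. We obtain the following three cases, in which $d_l$ records the decrease in $\iota$:
\[
\begin{array}{lll}
l\ge b:&X_l\in K_{n-1}(a,p-l),&d_l=p-l-b;\\
l=b-1:&X_l/t\in K_{n-1}(a-1,1),&d_l=p-b;\\
l\le b-2:\quad&X_l/t\in K_{n-1}(a-1,p-l),\quad&d_l=2p-1-l-b.
\end{array}
\]
Filtering by powers of $w_0$, we see that $\dim K_n(a,b)$ is at most the sum of the dimensions of these $p$ spaces. Moreover,
\[
\sum_{l=0}^{p-1}d_l=\sum_{l=0}^{p-1}(p-l-b)+(b-1)+(b-1)(p-1)=\tfrac12p(p-1).
\]
Thus the numbers $d_l-\frac12(p-1)$ have mean zero, and each has absolute value at most $2p$. The inductive hypothesis and Cauchy's inequality now give \eqref{3.2}.
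\end{proof}

Next let $j\ge1$, and put
\[
Q=p^j\quad\text{and}\quad n=1600j^2.
\]
Let $\mathcal A$ be the truncated ring in the variables $w_{i,h}$ $(0\le i<j,\ 0\le h\le n)$, and define
\[
F(t)=\prod_{i=0}^{j-1}l_i^{p-1},\quad\text{where}\quad l_i=\sum_{h=0}^nw_{i,h}t^{hp^i}.
\]
Each value of $F$ has rank only $Q^{-1}\dim\mathcal A$. The next lemma shows that a suitable combination of its coefficients has much larger rank.

\begin{lemma}\label{lemma3.2}
Some $\F$-linear combination of the coefficients of $F(t)$ has rank at least $\frac14\dim\mathcal A$.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the truncated ring in the variables $v_{i,h}$ $(0\le i<j,\ 1\le h\le n)$, so that $\dim\mathcal A=Q\dim\mathcal E$. Put $v_{i,0}=v_{i,n+1}=0$, and define a homomorphism of $\F[t]$-algebras $\pi:\mathcal A[t]\to\mathcal E[t]$ by
\begin{equation}\label{3.4}
w_{i,h}\mapsto t^{p^i}v_{i,h+1}-v_{i,h}.
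\end{equation}
Then $\pi(l_i)=0$. Over $\F(t)$ the map $\pi$ is surjective, and by comparing dimensions its kernel is $(l_0,\ldots,l_{j-1})$. This is the annihilator of $F$.\par

We first show that $\pi$ is nearly injective on $\mathcal A[t]_{<n/2}$. For $0\le s\le j$, let $\mathcal M_s$ be the set of the $p^{sn}$ monomials of $\mathcal E$ in the variables $v_{i,h}$ with $i<s$. If $\nu\in\mathcal M_s$ has degree $\nu_i$ in $v_{i,1},\ldots,v_{i,n}$, put
\[
T_\nu=n/2+\sum_{i<s}p^i\nu_i.
\]
As $\nu$ runs over $\mathcal M_s$, this quantity has mean $p^sn/2$ and variance $n(p^{2s}-1)/12$. Hence
\begin{equation}\label{3.5}
\sum_{\nu\in\mathcal M_s}|T_\nu-p^sn/2|\le p^{s(n+1)}\sqrt n.
\end{equation}
Let $\mathcal A_s$ be the truncated ring in the $w_{i,h}$ with $i\ge s$, and put
\[
\mathcal H_s=\bigoplus_{\nu\in\mathcal M_s}\nu\,\mathcal A_s[t]_{<T_\nu}.
\]
Making the substitution \eqref{3.4} for $i=s$ alone gives a map $\pi_s:\mathcal H_s\to\mathcal H_{s+1}$. The restriction of $\pi$ to $\mathcal H_0=\mathcal A[t]_{<n/2}$ is $\pi_{j-1}\circ\cdots\circ\pi_0$.\par

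The map $\pi_s$ preserves the monomial $\nu$, the monomial in $\mathcal A_{s+1}$, and the exponent of $t$ modulo $p^s$. When these are fixed, it becomes a map on a copy of $A_n[t^{p^s}]$, restricted to degree less than $a$ in $t^{p^s}$, where $|a-p^{-s}T_\nu|\le1$. Its kernel there is the space considered in Lemma \ref{lemma3.1}. On summing and using \eqref{3.5}, we find that
\[
\dim\ker\pi_s\le(1+3\sqrt n)\dim\mathcal A\le4\sqrt n\dim\mathcal A.
\]
Therefore
\begin{equation}\label{3.6}
\dim\ker(\pi|_{\mathcal H_0})\le4j\sqrt n\dim\mathcal A.
\end{equation}

\par Now let $Z$ be a combination of the coefficients of $F$ of maximal rank, say $\rho\dim\mathcal A$, and let $U\subseteq\mathcal A$ be its annihilator. We use an observation of Flanders \cite{Fla1962}. Every other combination $Z'$ maps $U$ into $Z\mathcal A$, since otherwise $Z+\lambda Z'$ would have larger rank for generic $\lambda$. Hence $Fuu'=0$ for all $u,u'\in U$.\par

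Consider the symmetric bilinear form on $\mathcal A\otimes\F(t)$ that sends $(X,X')$ to the coefficient of $\prod w_{i,h}^{p-1}$ in $FXX'$. Its radical is the annihilator of $F$, so it induces a non-degenerate form on $\mathcal E\otimes\F(t)$. The $\F(t)$-span of $\pi(U)$ is totally isotropic, and so has dimension at most $\frac12\dim\mathcal E$. This span therefore projects injectively onto the coordinates indexed by some set $\mathcal I\subseteq\mathcal M_j$ having at most $\frac12\dim\mathcal E$ elements. Since $\pi(\mathcal H_0)\subseteq\mathcal H_j$, we deduce from \eqref{3.5} that
\[
\dim_\F\pi(U[t]_{<n/2})\le\sum_{\nu\in\mathcal I}T_\nu\le(n/4+\sqrt n)\dim\mathcal A.
\]
By \eqref{3.6}, the left hand side is at least $\bigl(\frac12n(1-\rho)-4j\sqrt n\bigr)\dim\mathcal A$. Thus $\rho\ge\frac12-10j/\sqrt n=\frac14$.
\end{proof}

Finally, we find many disjoint copies of $F$ within the twists of a single polynomial.

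\begin{lemma}\label{lemma3.3}
Let $B$ be a positive multiple of $p-1$, and put $M=Bj(n+1)$ and $L=QM$. In the truncated ring with variables $w_0,\ldots,w_{M-1}$ and $\xi_0,\ldots,\xi_{B-1}$, put $w=\sum_{h<M}w_ht^h$. Then there are linear functionals $\Lambda_b$ on $\F[t]_{<L}$ such that, on extending scalars to this ring, one has
\[
\delta\Bigl(\sum_{b<B}\xi_b\Lambda_b(w^{[Q-1]})\Bigr)\le\theta^{B/(p-1)}.
\]
\end{lemma}

\begin{proof}
Divide $\{0,\ldots,M-1\}$ into consecutive blocks $I_0,\ldots,I_{Bj-1}$ of $n+1$ integers each. Define $\omega$ by taking $\omega(0)=0$ and, for $h\in I_l$,
\[
\omega(h+1)-\omega(h)=\begin{cases}2p^l,&\text{when $h+1\in I_l$},\\3p^l,&\text{otherwise}.\end{cases}
\]
Then $\omega(h)-2p^lh$ attains its minimum $\mu_l$ precisely on $I_l$. Put $w_\lambda(t)=\sum_h\lambda^{\omega(h)}w_ht^h$. When $0\le b<B$, $0\le i<j$ and $l=bj+i$, the expression
\[
\lambda^{-\mu_l}w_\lambda\bigl((\lambda^{-2p^{bj}}t)^{p^i}\bigr)=\sum_h\lambda^{\omega(h)-2p^lh-\mu_l}w_ht^{hp^i}
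\]
is a polynomial in $\lambda$ with constant term $\sum_{h\in I_l}w_ht^{hp^i}$.\par

Fix $b$, and multiply together the $(p-1)$-th powers of these expressions. We find that each coefficient of $w_\lambda^{[Q-1]}$, multiplied by a suitable power of $\lambda$, is a polynomial in $\lambda$ whose constant term is the corresponding coefficient of $t^{a_b}F_b(t)$. Here $a_b$ is an integer, and $F_b$ is a copy of $F$ in the variables indexed by $I_{bj}\cup\ldots\cup I_{bj+j-1}$. Let $Z_b$ be the combination of the coefficients of $F_b$ supplied by Lemma \ref{lemma3.2}. There are then functionals $\Lambda_{b,\lambda}$, defined for $\lambda\ne0$, for which
\[
z_\lambda=\sum_{b<B}\xi_b\Lambda_{b,\lambda}(w_\lambda^{[Q-1]})
\]
is a polynomial in $\lambda$ with $z_0=\sum\xi_bZ_b$. By Lemma \ref{lemma2.2}(a) and (d), we have $\delta(z_\lambda)\le\theta^{B/(p-1)}$ for some $\lambda\ne0$. The lemma follows on rescaling the variables $w_h$.
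\end{proof}

\section{Large Weyl sums}
We next prove a version of Theorem \ref{theorem1.2} with larger heights. Throughout this section we assume \eqref{1.4}, with $\eta\ge0$. Given a non-zero $g\in\F_q[t]$ and an integer $T$, we say that $(g,T)$ {\it controls} a set $\mathcal R_0\subseteq\mathcal R$ when
\[
\ord g\le T\quad\text{and}\quad\ord\{g\alpha_r\}<T-rN\quad(r\in\mathcal R_0).
\]

\begin{theorem}\label{theorem4.1}
There are positive numbers $C_1=C_1(q)$ and $C_2=C_2(q,D)$ such that, whenever
\[
T^*=C_1D(\log D)^5\eta+C_2
\]
is at most $N$, some pair $(g,T)$ with $T\le T^*$ controls $\mathcal R$.
\end{theorem}

Put $\ell_r(u)=\tr\res(\alpha_ru)$ and $\phi(u)=u^p$. Both maps are $\F_p$-linear on $\F_q[t]$. For any commutative $\F_p$-algebra $A$, we extend them $A$-linearly to $\F_q[t]\otimes_{\F_p}A$, and put
\[
u^{[r]}=\prod_i\phi^i(u)^{r_i}\quad\text{and}\quad P_r(u)=\ell_r(u^{[r]}).
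\]
On the subring $A[t]=\F_p[t]\otimes A$ this notation agrees with \eqref{3.1}, while for $u\in\F_q[t]$ one has $u^{[r]}=u^r$. In coordinates over $\F_p$, the expression $P_r$ is a form of degree $\sum r_i$.\par

Suppose that $(g,T)$ controls $\mathcal R_0$, with $T\le N$, and put $W=g\G_{N-T}\subseteq\G_N$. When $x\in\G_N$ and $y\in W$, the polynomial $((x+y)^r-x^r)/g$ has degree less than $rN-T$. Hence $P_r(x+y)=P_r(x)$ for $r\in\mathcal R_0$. Write $P=\sum_{r\in\mathcal R\setminus\mathcal R_0}P_r$ and $\zeta=\exp(2\pi{\rm i}/p)$, and let $\mathbb E$ denote an average. On applying Cauchy's inequality over the cosets of $W$ in \eqref{1.4}, we obtain
\begin{equation}\label{4.1}
q^{-2\eta}\le\mathbb E_{x\in\G_N,\,y\in W}\,\zeta^{P(x+y)-P(x)}.
\end{equation}
A second application gives
\begin{equation}\label{4.2}
q^{-4\eta}\le\mathbb E_{x,y'\in\G_N,\,y\in W}\,\zeta^{P(x+y+y')-P(x+y)-P(x+y')+P(x)}.
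\end{equation}

\par Let $\mathcal R(d,j)$ be the class of those $r\in\mathcal R$ having exactly $j$ digits in base $p$, with sum $d$. We list the non-empty classes in order of decreasing $d$ and, for equal $d$, in order of decreasing $j$. The last class is $\{1\}$. Given $j$, let $B$ be the least positive multiple of $p-1$ with
\begin{equation}\label{4.3}
\theta^{B/(p-1)}<q^{-4(2j-1)\eta},
\end{equation}
and define $Q$, $M$ and $L=L_j$ as in Lemma \ref{lemma3.3}. Then $B\ll_qj(\eta+1)$, whence
\begin{equation}\label{4.4}
L_j\ll_qp^jj^4(\eta+1).
\end{equation}
Finally, put $C_0=2D^3$.

\begin{lemma}\label{lemma4.2}
Let $\mathcal C=\mathcal R(d,j)$ be a non-empty class with $d\ge2$, and let $\mathcal R_0$ be the union of the classes preceding it. Suppose that $(g,T)$ controls $\mathcal R_0$, and that
\[
T'=T+3L_j+DC_0\le N.
\]
Then some pair $(g',T')$ controls $\mathcal R_0\cup\mathcal C$.
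\end{lemma}

\begin{proof}
Write $\kappa=j-1$. Give the coordinates of $x$ weight $2$, and those of $y$ and $y'$ weight $1$. Every monomial in the exponent of \eqref{4.2} has degree at most $d$ and involves both $y$ and $y'$. Its weight is therefore at most $2d-2$, and the part of weight $2d-2$ is
\[
H(x,y,y')=\sum_r\sum_{0\le i,i'\le\kappa}a_r(i,i')\,\ell_r\bigl(\phi^i(y)\phi^{i'}(y')x^{[r-p^i-p^{i'}]}\bigr).
\]
Here $r$ runs over the classes $\mathcal R(d,j')$ with $j'\le j$. The coefficient $a_r(i,i')$ is $r_ir_{i'}$ when $i\ne i'$, and $r_i(r_i-1)$ when $i=i'$, and terms with zero coefficient are omitted. Since $p\nmid r$ and $d\ge2$, the element $a_r(0,\kappa)$ of $\F_p$ is non-zero precisely when $r\in\mathcal C$. We raise \eqref{4.2} to the power $2\kappa+1$, using independent copies of the variables, and apply Lemma \ref{lemma2.1}. Thus
\begin{equation}\label{4.5}
q^{-4(2j-1)\eta}\le\delta\Bigl(\sum_{c=0}^{2\kappa}H(x_c,y_c,y'_c)\Bigr).
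\end{equation}
By Lemma \ref{lemma2.2}(b), this inequality survives any substitution of elements of the maximal ideal of a truncated ring for the variables. We choose a substitution that first selects the pair $(i,i')$, and then separates the exponents $r$.\par

Define $\gamma_c\in\F_p[X]$ by
\[
\Phi(X,Y)=\prod_{l=0}^{2\kappa-1}\bigl(Y^{p^\kappa}-X^{p^l}\bigr)=\sum_{c=0}^{2\kappa}\gamma_c(X)Y^{cp^\kappa}.
\]
When $0\le i,i'\le\kappa$, one has $\Phi(t^{p^i},t^{p^{i'}})=0$ unless $(i,i')=(0,\kappa)$, whereas $\Delta=\Phi(t,t^{p^\kappa})$ is non-zero. The numbers $\deg\gamma_c$, $cp^\kappa$ and $\deg\Delta$ are all at most $C_0$. Put
\[
N_0=N-M-C_0\quad\text{and}\quad N_1=N-T-L-C_0.
\]
Our hypothesis ensures that $N_0\ge0$ and $N_1\ge2L+D$.\par

Fix an integer $h$ with $0\le h\le N_0$, and take $w$ and $\xi_b$ as in Lemma \ref{lemma3.3}. For arbitrary $u_{b,r}\in\G_{N_1}\otimes_{\F_p}\F$, put
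\[
Y=\sum_{b<B}\sum_{r\in\mathcal C}\xi_bu_{b,r}w^{[Q-r]},
\]
and substitute
\[
x_c=t^hw,\qquad y_c=g\gamma_c(t)Y,\qquad y'_c=t^{cp^\kappa+h}w.
\]
This is permissible, since $x_c$ and $y_c'$ have degree less than $N$, and $\gamma_cY$ has degree less than $N-T$. The sum over $c$ produces the factor $\Phi(t^{p^i},t^{p^{i'}})$ inside $\ell_r$, and so
\[
\sum_cH(x_c,y_c,y'_c)=\sum_{r\in\mathcal C}a_r(0,\kappa)\,\ell_r\bigl(g\Delta t^{h(r-1)}Yw^{[r-1]}\bigr).
\]

\par Let $r,r'\in\mathcal C$. The digits of $Q-r'$ are obtained by subtracting those of $r'-1$ from $p-1$. If $r\ne r'$, then some digit of $r-1$ exceeds the corresponding digit of $r'-1$, because the two digit sums are equal. In this case $w^{[r-1]}w^{[Q-r']}$ has a factor $w(t^{p^i})^p$, which is zero. If $r=r'$, the product is $w^{[Q-1]}$. Consequently,
\[
\sum_cH(x_c,y_c,y'_c)=\sum_{b<B}\xi_b\Lambda_b(w^{[Q-1]}),
\]
where
\begin{equation}\label{4.6}
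\Lambda_b(G)=\sum_{r\in\mathcal C}a_r(0,\kappa)\,\ell_r\bigl(g\Delta t^{h(r-1)}u_{b,r}G\bigr).
\end{equation}
If every functional on $\F[t]_{<L}$ had the form \eqref{4.6}, then Lemma \ref{lemma3.3} and \eqref{4.5} would contradict \eqref{4.3}. Hence the functionals $G\mapsto\ell_r(g\Delta t^{h(r-1)}uG)$, with $r\in\mathcal C$ and $u\in\G_{N_1}$, have a common zero $G_h\ne0$. They are defined over $\F_p$, so we may take $G_h\in\F_p[t]_{<L}$. By the non-degeneracy of the trace, it follows that for each $r\in\mathcal C$ one has
\begin{equation}\label{4.7}
\res(\alpha_rg\Delta G_ht^a)=0\quad\text{when}\quad h(r-1)\le a<h(r-1)+N_1.
\end{equation}

\par It remains to join these ranges together. Put $g'=g\Delta G_0$, and fix $r\in\mathcal C$. We claim that
\begin{equation}\label{4.8}
\res(\alpha_rg't^a)=0\quad\text{when}\quad0\le a<N_0(r-1)+N_1-L.
\end{equation}
Otherwise, let $a$ be the least exception. By \eqref{4.7} with $h=0$, we have $a\ge N_1\ge L$. Let $h\le N_0$ be maximal with $h(r-1)\le a-L$. Then $a+L\le h(r-1)+N_1$. Indeed, this follows from the range of $a$ when $h=N_0$, and from the inequality $N_1\ge2L+D$ when $h<N_0$. Now consider
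\[
\res(\alpha_rg\Delta G_0G_ht^{a-\deg G_h}).
\]
Expanding $G_h$ and using the minimality of $a$, we find that this residue is non-zero. Expanding $G_0$ and using \eqref{4.7}, we find that it is zero. This contradiction proves \eqref{4.8}.\par

Since $(r-1)M\le L$, we have
\[
N_0(r-1)+N_1-L=rN-T-2L-(r-1)M-rC_0\ge rN-T'.
\]
Thus $\ord\{g'\alpha_r\}<T'-rN$ for $r\in\mathcal C$. As $\ord(\Delta G_0)\le T'-T$, the same bound holds for $r\in\mathcal R_0$, and also $\ord g'\le T'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem4.1}]
The pair $(1,0)$ controls the empty set. We apply Lemma \ref{lemma4.2} to the classes with $d\ge2$ in turn. If $J$ is the number of digits of $D$ in base $p$, then $j\le J$ and $d\le(p-1)J$. By \eqref{4.4}, the total increase in $T$ is at most
\[
(p-1)J\sum_{j\le J}(3L_j+DC_0)\le C_1D(\log D)^5\eta+C_2,
\]
for suitable $C_1(q)$ and $C_2(q,D)$. Every application is therefore legitimate, and we reach a pair $(g,T)$ with $T\le T^*$ that controls $\mathcal R\setminus\{1\}$. Now \eqref{4.1} shows that the character $y\mapsto e(\alpha_1y)$ has non-zero average on $g\G_{N-T}$. It is therefore trivial there, and $\ord\{g\alpha_1\}<T-N$.
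\end{proof}

\section{The major arcs}
We reduce the heights in Theorem \ref{theorem4.1} by a local estimate of the type introduced by Hua \cite{Hua1940}. Let $E$ be a local field of characteristic $p$, with ring of integers $O$ of measure $1$, and with uniformiser $\varpi$. Let $\Omega$ be the size of the residue field, and normalise the absolute value by $|\varpi|=\Omega^{-1}$. Let $\chi$ be an additive character of $E$ that is trivial on $O$ but not on $\varpi^{-1}O$.\par

We remove $p$-th powers as in \cite[\S\S2 and 3]{CGLLW}. By the self-duality of $E$ (see \cite[Chapter II, \S5]{Wei1967}), for each $\beta\in E$ there is an element $\psi(\beta)$ with $\chi(\beta x^p)=\chi(\psi(\beta)x)$ for all $x\in E$. By considering $x\in\varpi^{\lceil v/p\rceil}O$, one sees that
\begin{equation}\label{5.1}
|\beta|\le\Omega^v\quad\text{implies}\quad|\psi(\beta)|\le\Omega^{\lceil v/p\rceil}.
\end{equation}

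\begin{lemma}\label{lemma5.1}
Let $v$ be a positive integer, and let $h(x)=\sum_{r\in\mathcal R}\beta_rx^r\in E[x]$ satisfy $\max|\beta_r|\ge\Omega^v$. Then
\[
\biggl|\int_O\chi(h(x))\,{\rm d}x\biggr|\le D^{1+\log_2v}\,\Omega^{-v/D}.
\]
\end{lemma}

\begin{proof}
We use induction on $v$. Write $\max|\beta_r|=\Omega^V$, so that $V\ge v$. If $V=1$, the integral is a normalised character sum over the residue field, for a polynomial whose degree is coprime to $p$ and at most $D$. By Weil's bound \cite[Theorem 5.38]{LN1997}, its modulus is at most $(D-1)\Omega^{-1/2}$, and this suffices.\par

Suppose then that $V\ge2$. By Taylor expansion, the integral over $x+\varpi^{\lceil V/2\rceil}O$ vanishes unless
\begin{equation}\label{5.2}
|\varpi^Vh'(x)|\le\Omega^{-\lfloor V/2\rfloor}.
\end{equation}
The exponents $r$ are coprime to $p$, so the largest coefficient of $\varpi^Vh'$ is a unit. For $x\in O$ it follows that $|\varpi^Vh'(x)|=\prod|x-\tau|$, where $\tau$ runs with multiplicity over the roots of $h'$ in $\overline E$ with $|\tau|\le1$. Every solution of \eqref{5.2} is thus within $\Omega^{-\lfloor V/2\rfloor/(D-1)}$ of such a root. Put
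\[
n=\bigl\lceil\max(1,\lfloor v/2\rfloor)/(D-1)\bigr\rceil.
\]
We conclude that at most $D-1$ cosets $x_0+\varpi^nO$ contribute to the integral. If $v\le nD$, the trivial bound on these cosets completes the proof. Otherwise we have $1\le v-nD\le v/2$.\par

The coefficients of $h(x_0+x)$ have absolute value at most $\Omega^V$. Equality holds for some exponent coprime to $p$, because translation by $x_0$ preserves the size of the largest coefficient of $h'$. Use $\psi$ repeatedly to remove the non-zero exponents divisible by $p$. This gives $\chi(h(x_0+x))=\chi(h(x_0))\chi(\widetilde h(x))$, where $\widetilde h$ has exponents in $\mathcal R$. Since $\lceil V/p\rceil<V$, it follows from \eqref{5.1} that $\widetilde h$ still has a coefficient of absolute value $\Omega^V$. Hence $\widetilde h(\varpi^nx)$ has a coefficient of absolute value at least $\Omega^{v-nD}$. By the inductive hypothesis, our integral has modulus at most
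\[
(D-1)\Omega^{-n}D^{\log_2v}\,\Omega^{-(v-nD)/D}\le D^{1+\log_2v}\,\Omega^{-v/D}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem1.2}]
Take $c_q=1/(2C_1)$. If $N<2C_2$, the conclusion holds with $g=1$ once $C\ge2DC_2$. Otherwise $T^*\le N$, and Theorem \ref{theorem4.1} supplies a pair $(g_0,T)$ with $T\le N$ that controls $\mathcal R$. Put $\beta_r=\{g_0\alpha_r\}/g_0$, and write $\alpha_r=a_r/g+\beta_r$, where $g$ is monic and shares no common factor with all the $a_r$. Then $g$ divides $g_0$, and
\[
\ord\beta_r<T-rN-\ord g\quad(r\in\mathcal R).
\]
On the set of $u\in\K_\infty$ with $\ord u<N$, the function $e(\sum\beta_ru^r)$ is therefore invariant under translation by elements of order less than $\ord g$. Each coset of $\G_{\ord g}$ in $\G_N$ is a complete set of residues modulo $g$. Hence $q^{-N}$ times the sum in \eqref{1.4} is equal to
\begin{equation}\label{5.3}
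\Bigl(\mathbb E_{u\bmod g}\,e\Bigl(\sum_ra_ru^r/g\Bigr)\Bigr)\int_{\ord x\le0}e\Bigl(\sum_r\beta_rt^{r(N-1)}x^r\Bigr)\,{\rm d}x,
\end{equation}
where the domain of integration has measure $1$.\par

By partial fractions and the Chinese remainder theorem, the first factor is a product of integrals as in Lemma \ref{lemma5.1}. There is one for each prime power $\varpi^v$ exactly dividing $g$, with $\Omega=q^{\ord\varpi}$ and with $\chi$ obtained by applying $e(\cdot)$ to the polar part at $\varpi$. For the second factor we take $E=\K_\infty$ and $\chi(x)=e(x/t^2)$, and put
\[
v_\infty=\max\Bigl(0,\ \max_r\bigl(\ord\beta_r+r(N-1)+2\bigr)\Bigr).
\]
We apply the lemma with $v=v_\infty$ if $v_\infty\ge1$, and use the trivial bound otherwise.\par

Put $\varepsilon'=1/D-1/(D+\varepsilon)$. When $\Omega^{\varepsilon'}\ge D$, one has $D^{1+\log_2v}\le\Omega^{\varepsilon'v}$ for all $v\ge1$. At the finitely many remaining places, the same holds up to a constant factor. Thus \eqref{1.4} and \eqref{5.3} give
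\[
q^{-\eta}\ll_{q,D,\varepsilon}q^{-(\ord g+v_\infty)/(D+\varepsilon)},
\]
whence $\ord g+v_\infty\le(D+\varepsilon)\eta+O_{q,D,\varepsilon}(1)$. Since
\[
\ord\{g\alpha_r\}\le\ord g+\ord\beta_r\le-rN+\ord g+v_\infty+D,
\]
the theorem follows.
\end{proof}

\section{Equidistribution in $\T$}
We recall from \cite[Lemma 3.2]{CGLLW} that for every polynomial $f$ as in \eqref{1.1}, of degree at most $D$, there are $\widetilde\alpha_r\in\K_\infty$ such that
\[
e(f(u))=e\Bigl(\alpha_0+\sum_{r\in\mathcal R}\widetilde\alpha_ru^r\Bigr)\quad(u\in\K_\infty),
\]
and such that $\widetilde\alpha_k=\alpha_k$ whenever $k$ satisfies \eqref{1.2}.

\begin{proof}[Proof of Theorem \ref{theorem1.1}]
We may suppose that $N>\ord s$. Put
\[
\Theta=\Theta_{k,N}(\alpha_k),\quad H=\lfloor\Theta/(D+2)\rfloor,\quad\Xi=q^{-\sigma N}+q^{-\Theta/(D+2)},\quad N'=N+\ord m.
\]
For non-zero $h\in\G_H$, orthogonality gives
\begin{equation}\label{6.1}
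\sum_{u\in\G_N}e(hf(mu+s))=\mathbb E_{b\bmod m}\,e(-bs/m)\sum_{u\in\G_{N'}}e(hf(u)+bu/m).
\end{equation}
Suppose that one of the inner sums has modulus $q^{N'-\eta}$, with $\eta\le\sigma N'$. The index $k$ satisfies \eqref{1.2} also for the set $\mathcal K\cup\{1\}$. After the reduction just recalled, the coefficient of $u^k$ is therefore $h\alpha_k$, or $h\alpha_1+b/m$ when $k=1$. We apply Theorem \ref{theorem1.2} with $\varepsilon=1$, and use the polynomial $ghm$ in the definition of $\Theta$. This yields
\[
\Theta\le(D+1)\eta+H+\ord m+C,
\]
so that $\eta\ge\Theta/(D+2)-O(1)$. The inner sums with $\eta>\sigma N'$ are $O(q^{N-\sigma N})$. Hence the sum \eqref{6.1} is $O(q^N\Xi)$.\par

Now let $\mathcal B=\{\xi\in\T:\ord(\xi-\beta)<-H'\}$, a ball of measure $q^{-H'}$. The indicator function of the condition $\{\xi\}\in\mathcal B$ is
\[
q^{-H'}\sum_{h\in\G_{H'}}e(h(\xi-\beta)).
\]
When $H'\le H$, the term $h=0$ contributes $\mu(\mathcal B)$ to the proportion being counted, and the other terms contribute $O(\Xi)$. When $H'>H$, the ball $\mathcal B$ lies in a ball of measure $q^{-H}\ll\Xi$, to which the previous case applies. Both $\mu(\mathcal B)$ and the proportion in question are then $O(\Xi)$. This completes the proof.
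\end{proof}

\begin{thebibliography}{99}

\bibitem{Ack2025} E. Ackelsberg, \emph{A Weyl equidistribution theorem over function fields}, arXiv:2509.18789.

\bibitem{AB2026} E. Ackelsberg and V. Bergelson, \emph{A note on polynomial equidistribution and recurrence in finite characteristic}, arXiv:2603.22143.

\bibitem{BL2016} V. Bergelson and A. Leibman, \emph{A Weyl-type equidistribution theorem in finite characteristic}, Adv. Math. \textbf{289} (2016), 928--950.

\bibitem{BDG2016} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. (2) \textbf{184} (2016), 633--682.

\bibitem{Car1952} L. Carlitz, \emph{Diophantine approximation in fields of characteristic $p$}, Trans. Amer. Math. Soc. \textbf{72} (1952), 187--208.

\bibitem{CGLLW} J. Champagne, Z. Ge, T. H. L\^e, Y.-R. Liu and T. D. Wooley, \emph{Equidistribution of polynomial sequences in function fields: resolution of a conjecture}, arXiv:2512.16118.

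\bibitem{CHLLTV} E. Chattopadhyay, P. Hatami, C. H. Lee, S. Lovett, A. Tal and E. Viola, \emph{Exponential correlation bounds for polynomials}, arXiv:2609.28839.

\bibitem{Fla1962} H. Flanders, \emph{On spaces of linear transformations with bounded rank}, J. London Math. Soc. \textbf{37} (1962), 10--16.

\bibitem{HM1993} C. Han and P. Monsky, \emph{Some surprising Hilbert--Kunz functions}, Math. Z. \textbf{214} (1993), 119--135.

\bibitem{Hua1940} L.-K. Hua, \emph{On an exponential sum}, J. Chinese Math. Soc. \textbf{2} (1940), 301--312.

\bibitem{KLZ2014} W. Kuo, Y.-R. Liu and X. Zhao, \emph{Multidimensional Vinogradov-type estimates in function fields}, Canad. J. Math. \textbf{66} (2014), 844--873.

\bibitem{LLW2025} T. H. L\^e, Y.-R. Liu and T. D. Wooley, \emph{Equidistribution of polynomial sequences in function fields, with applications}, arXiv:1311.0892.

\bibitem{LN1997} R. Lidl and H. Niederreiter, \emph{Finite fields}, 2nd edition, Cambridge University Press, 1997.

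\bibitem{Mon1994} H. L. Montgomery, \emph{Ten lectures on the interface between analytic number theory and harmonic analysis}, CBMS Regional Conference Series in Mathematics \textbf{84}, Amer. Math. Soc., 1994.

\bibitem{Saw2024} W. Sawin, \emph{The asymptotic in Waring's problem over function fields via a singular locus in the circle method}, arXiv:2412.14053.

\bibitem{Smo1993} R. Smolensky, \emph{On representations by low-degree polynomials}, Proceedings of the 34th Annual Symposium on Foundations of Computer Science (1993), 130--138.

\bibitem{Wei1967} A. Weil, \emph{Basic number theory}, Springer, 1967.

\bibitem{Wey1916} H. Weyl, \emph{\"Uber die Gleichverteilung von Zahlen mod. Eins}, Math. Ann. \textbf{77} (1916), 313--352.

\bibitem{Woo2019} T. D. Wooley, \emph{Nested efficient congruencing and relatives of Vinogradov's mean value theorem}, Proc. London Math. Soc. (3) \textbf{118} (2019), 942--1016.

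\end{thebibliography}
\end{document}
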